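\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\dem}{\noindent{\bf Proof : }}
\newcommand{\findem}{\hfill$\square$\par\medskip}
\newcommand{\mb}{\medskip\noindent}
\newcommand{\gb}{\bigskip\noindent}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\WW}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\ind}{{\bf 1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{A maximal characterization of Wasserstein distances and applications to metric embeddings.}
\author{Claude}
\date{Autonomous unpublished manuscript}

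\begin{document}

\maketitle

\begin{abstract}
We describe the Wasserstein distance $W_p$ on $\R^d$, $1<p<\infty$, by means of a maximal function, following Bernicot's treatment of dual Sobolev norms. This yields an interpolation theorem for Poincar\'e inequalities with values in the Wasserstein space $\PP_p(\R^d)$. We use it to settle two problems of Andoni, Naor and Neiman. First, some $n$-point metric spaces have distortion at least $(\log n)^{1-\frac1{2p}-o(1)}$ in $\PP_p(\R^d)$, so the upper bound $\sqrt{\log n}$ that they asked about for $p=2$ is false. Second, for $d\geq 3$ the $\theta$-snowflakes of all finite metric spaces embed in $\PP_p(\R^d)$ with bounded distortion if and only if $\theta\leq 1/p$. This disproves their conjecture for $p>2$.
\end{abstract}

\mb {\bf Key-words~:} Maximal inequalities, Wasserstein spaces, interpolation, bi-Lipschitz embeddings.

\mb {\bf MSC~:} 46B85-49Q22-42B25.

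\tableofcontents

\gb
On the real line, the Wasserstein distance $W_p$ between two probability measures is the $L^p$ distance between their quantile functions. Hence an $L^p$ Poincar\'e inequality for real functions on a graph also holds for maps with values in $\PP_p(\R)$. In dimension three the situation is very different. Let $c_{p,d}(X,\rho)$ be the least distortion with which a finite metric space $(X,\rho)$ embeds in $\PP_p(\R^d)$. Andoni, Naor and Neiman proved in \cite[Theorem 1]{ANN} that for every $p\in(1,\infty)$ and every finite metric space,
\begin{equation}\label{eq:ANN}
c_{p,3}\big(X,\rho^{1/p}\big)=1.
\end{equation}
It is then natural to ask how much more can be embedded. They left the two following problems.

\mb {\bf Problem A} (\cite[\S1.5.1]{ANN}). Let $1<p\leq 2$. Does every $n$-point metric space satisfy $c_{p,3}(X,\rho)\lesssim(\log n)^{1-1/p}$~?

\mb {\bf Problem B} (conjectured in \cite[\S1.2]{ANN}). Let $p>2$. Does every finite metric space satisfy $c_{p,3}(X,\sqrt\rho\,)\lesssim 1$~?

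\mb Both statements are suggested by Markov type. This invariant provides $n$-point spaces with
$$c_{p,3}(X,\rho^\theta)\gtrsim(\log n)^{\theta-1/\min(p,2)},$$
see \cite{ANN} for $p\leq2$ and Zolotov \cite{Z} for $p>2$. When $p\leq 2$ and $\theta=1$, one can also get the lower bound $\sqrt{\log n}$ from Markov convexity \cite{LNP,MN2}, because $\PP_p(\R^d)$ is a Lipschitz quotient of an $L^p$ space. This disposes of Problem A for $p<2$, but not for $p=2$, the case on which \cite{ANN} focuses. To our knowledge, no lower bound larger than $\sqrt{\log n}$ was available for any $p\in(1,\infty)$.

\gb We answer both problems in the negative. Throughout, $p\in(1,\infty)$ and $d\geq1$ are fixed, and the implicit constants may depend on them.

\begin{thm}\label{thm:A}
For every large $n$, there is an $n$-point metric space $(X,\rho)$ with
$$ c_{p,d}(X,\rho)\gtrsim \frac{(\log n)^{1-\frac1{2p}}}{(\log\log n)^{5/2}}.$$
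\end{thm}

\noindent The exponent exceeds both $1-1/p$ and $1/2$ for every $p>1$. It equals $3/4$ for $p=2$.

\begin{thm}\label{thm:B}
Let $X$ be a connected regular graph with $n\geq2$ vertices, whose simple random walk has spectral gap at least $\beta>0$. For every family $(\mu_x)_{x\in X}$ in $\PP_p(\R^d)$,
$$ \E_{x,x'\in X}\, W_p^p(\mu_x,\mu_{x'})\leq C(p,d,\beta)\,\log n\ \ \E_{\{x,x'\}\ \mathrm{edge}}\, W_p^p(\mu_x,\mu_{x'}).$$
Consequently, for $d\geq3$ and $\theta\in(0,1]$, the quantity $c_{p,d}(X,\rho^\theta)$ is bounded over all finite metric spaces if and only if $\theta\leq1/p$.
\end{thm}

\noindent So the exponent $1/p$ in (\ref{eq:ANN}) is optimal for all $p$. The obstruction behind these results also applies to spaces which have Markov type $2$ and are Markov $2$-convex.

\begin{thm}\label{thm:C}
For every large $k$, some flat torus of dimension $k$ has a finite subset $X$ with
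$$c_{p,d}(X)\gtrsim k^{\frac{p-1}{2p}}(\log k)^{-\frac3{2p}}.$$
In particular, $\PP_2(\R^d)$ does not contain with bounded distortion all the finite subsets of Alexandrov spaces of nonnegative curvature.
\end{thm}

\gb The method comes from Bernicot \cite{B}. The norm of $W^{-1,p}$ is not a lattice norm, which obstructs interpolation. Bernicot compares it with the Lebesgue norm of a maximal function, interpolates that function, and concludes by duality. The distance $W_p$ is a nonlinear counterpart of a weighted $W^{-1,p}$ norm (see \cite{Pe} for $p=2$), and we follow the same scheme. Since our weights are arbitrary measures, the theorems of \cite{B} do not apply, and we place the maximal operator $\M$ on the test functions. In Section \ref{sec:max} we prove that, for a small $\varepsilon_0>0$,
\begin{equation}\label{eq:max}
W_p^p(\mu,\nu)\underset{(a)}{\lesssim}\ \sup_u\left[\int u\,d(\mu-\nu)-\varepsilon_0\|\M u\|_{L^p(\nu)}^p\right]\underset{(b)}{\lesssim}W_p^p(\mu,\nu).
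\end{equation}
As in \cite{B}, the substantial inequality is $(a)$. In Section \ref{sec:interp} it allows us to transfer $L^\infty$ and $L^r$ bounds for one scalar linear operator to a Poincar\'e inequality for measures. The gain is that the $L^\infty$ bound multiplies $W_p^p$ to the first power only, instead of the power $p$. Section \ref{sec:appl} applies this to expanders and to certain circulant graphs.

\section{Preliminaries}

We write $a\lesssim b$ when $a\leq Cb$ with $C=C(p,d)$, and $a\simeq b$ when $a\lesssim b\lesssim a$. The conjugate exponent of $r$ is $r'$, and $|\cdot|$ is the Euclidean norm (or the cardinality). Finite sets and multisets carry the uniform probability unless another one is specified. We set
$$ I_p:=[(p+1)',p']=\{q',\ p\leq q\leq p+1\}.$$
Let $\D_j$ be the family of half-open dyadic cubes of $\R^d$ with side $2^j$, and $\D=\bigcup_{j\in\Z}\D_j$. For $Q\in\D$, $\ell(Q)$ is its side and $3Q$ is the closed concentric cube with side $3\ell(Q)$. A point belongs to at most $4^d$ of the cubes $3Q$, $Q\in\D_j$. Balls are closed.

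\subsection{Wasserstein distances}

The space $\PP_p(\R^d)$ consists of the probability measures with a finite moment of order $p$. Its metric is
$$W_p^p(\mu,\nu)=\min_\gamma\int|y-z|^p\,d\gamma(y,z),$$
where $\gamma$ runs over the couplings of $\mu$ and $\nu$. Finitely supported measures are dense. For such measures and an optimal $\gamma$, Kantorovich duality \cite{V} gives functions $\phi$ on $\supp\mu$ and $\psi$ on $\supp\nu$ such that
\begin{equation}\label{eq:kanto}
\phi(y)-\psi(z)\leq|y-z|^p,\qquad\text{with equality on }\supp\gamma.
\end{equation}

\begin{df}
The distortion $c_{p,d}(X,\rho)$ is the infimum of the numbers $K$ for which there are $t>0$ and $(\mu_x)_{x\in X}$ with
$$t\rho(x,x')\leq W_p(\mu_x,\mu_{x'})\leq Kt\rho(x,x')\qquad\text{for all }x,x'\in X.$$
\end{df}

\subsection{Semigroups with a spectral gap}

\begin{lem}\label{lem:gap}
Let $H_t=e^{-t\LL}$ be a symmetric Markov semigroup on a set with $n$ points, with $\LL\geq\beta>0$ on the functions of mean zero. There is $c=c(p)>0$ such that
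\begin{align}
\|H_t-\E\|_{r\to r}&\leq\min\big(2,\sqrt n\,e^{-\beta t}\big)&&\text{for }1\leq r\leq\infty,\label{eq:gap1}\\
\|H_t-\E\|_{r\to r}&\leq 2e^{-c\beta t}&&\text{for }r\in I_p.\label{eq:gap2}
\end{align}
Moreover $\Phi:=\int_0^\infty(H_tf-\E f)\,dt$ solves $\LL\Phi=f-\E f$.
\end{lem}

\dem The norm is at most $e^{-\beta t}$ for $r=2$, and at most $2$ for every $r$. Since $\|f\|_2\leq\|f\|_\infty\leq\sqrt n\|f\|_2$, (\ref{eq:gap1}) holds for $r=\infty$, and by symmetry for $r=1$. The remaining bounds follow from the Riesz--Thorin theorem, and the last assertion from the spectral theorem. \findem

\subsection{Signs and lattice points}

The next two lemmas are standard. The first one is the usual construction of signs with limited independence.

\begin{lem}\label{lem:signs}
For $k\geq2$, there is a multiset $\Sigma$ of vectors of $\{-1,1\}^k$, with $\log|\Sigma|\lesssim\log k$, such that $\E_{s\in\Sigma}\,s_is_l=0$ for $i\neq l$ and
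$$\Big\|\sum_ic_is_i\Big\|_{L^{p'}(\Sigma)}\lesssim|c|\qquad\text{for all }c\in\R^k.$$
\end{lem}

\dem Let $b=\lceil p'/2\rceil$. Take a field with $2^m$ elements, $k\leq2^m<2k$, distinct elements $\xi_1,\dots,\xi_k$ of it, and a nonzero $\mathbb F_2$-linear form $\chi$ on it. To each polynomial $P$ of degree less than $2b$ associate $s_i=(-1)^{\chi(P(\xi_i))}$. This gives at most $(2k)^{2b}$ vectors, and any $2b$ of their coordinates are independent uniform signs. So $\sum c_is_i$ has the same moment of order $2b$ as a Rademacher sum, and Khintchine's inequality concludes. \findem

\begin{lem}\label{lem:count}
A Euclidean ball of $\R^k$ with radius $t\geq\sqrt k$ contains at most $(7t/\sqrt k)^k$ points of $\Z^k$.
\end{lem}

\dem The unit cubes centered at these points lie in a ball of radius $3t/2$. The unit ball has volume at most $(2\pi e/k)^{k/2}$, and $\frac32\sqrt{2\pi e}<7$. \findem

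\section{Maximal characterization of Wasserstein distances}\label{sec:max}

\subsection{Test functions and their maximal function.}

\begin{df}
A \emph{test function} is a function $u\in C^\infty(\R^d)$, together with a locally finite decomposition $\nabla u=\sum_{j\in\Z}g_j$ into smooth vector fields such that
\begin{equation}\label{eq:test}
|\partial^\alpha g_j|\leq2^{j(p-1-|\alpha|)}\qquad\text{for }|\alpha|\leq d.
\end{equation}
Its \emph{maximal function} is
$$\M u(y):=\sup\big\{2^j,\ g_j\not\equiv0\text{ on }B(y,3\sqrt d\,2^j)\big\},$$
with $\sup\emptyset=0$. A cube $Q\in\D_j$ is \emph{active} for $u$ if $g_j\not\equiv0$ on $3Q$.
\end{df}

If $Q$ is active, then $\M u\geq\ell(Q)$ on $3Q$. Hence, for every measure $\nu$,
\begin{equation}\label{eq:active}
\sum_{Q\ \mathrm{active}}\ell(Q)^p\,\nu(3Q)\leq4^d\sum_j2^{jp}\,\nu\{\M u\geq2^j\}\lesssim\|\M u\|_{L^p(\nu)}^p.
\end{equation}

We begin with the easy half of (\ref{eq:max}).

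\begin{prop}\label{prop:easy}
For finitely supported probability measures $\mu,\nu$ and every test function $u$,
$$\int u\,d(\mu-\nu)\lesssim W_p^p(\mu,\nu)+W_p(\mu,\nu)\,\|\M u\|_{L^p(\nu)}^{p-1}.$$
\end{prop}

\dem If $g_j$ does not vanish on the segment $[y,z]$, then $2^j<|y-z|$ or $2^j\leq\M u(z)$. Summing (\ref{eq:test}) over these $j$ gives
$$|u(y)-u(z)|\lesssim|y-z|^p+|y-z|\,\M u(z)^{p-1}.$$
We integrate against an optimal coupling and use H\"older's inequality. \findem

\subsection{The reverse inequality.}

\begin{thm}\label{thm:reverse}
For finitely supported probability measures $\mu,\nu$, there is a test function $u$ such that
$$ W_p^p(\mu,\nu)\lesssim\int u\,d(\mu-\nu)\qquad\text{and}\qquad\|\M u\|_{L^p(\nu)}\leq3\,W_p(\mu,\nu).$$
\end{thm}

\dem Let $W=W_p(\mu,\nu)$. If $W=0$ we take $u=0$ and $g_j=0$, so assume $W>0$. Let $\gamma$ be an optimal coupling, with $\phi,\psi$ as in (\ref{eq:kanto}). We define a local scale by
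$$\lambda(w):=W+\min_{(y,z)\in\supp\gamma}\big(|y-z|+|w-y|\big).$$
This function is $1$-Lipschitz. For $(y,z)\in\supp\gamma$, we have $\lambda(y)\leq W+|y-z|$ and $\lambda(z)\leq W+2|y-z|$. Therefore
\begin{equation}\label{eq:lambda}
\|\lambda\|_{L^p(\mu)}\leq2W\qquad\text{and}\qquad\|\lambda\|_{L^p(\nu)}\leq3W.
\end{equation}

\mb {\bf Step 1~: a Lipschitz potential.} Let $\Theta(w,w')$ be the infimum of $\int_c\lambda^{p-1}$ over the rectifiable curves $c$ joining $w$ to $w'$. We claim that there is $C_0=C_0(p)$ such that
\begin{equation}\label{eq:claim}
\phi(y)-\psi(z)\leq C_0\,\Theta(y,z)\qquad\text{for all }y\in\supp\mu,\ z\in\supp\nu.
\end{equation}
Let $c:[0,L]\to\R^d$ join $y$ to $z$, parametrized by arc length. Put $t_0=0$ and, as long as $t_i\leq L$,
$$w_i=c(t_i),\qquad\lambda_i=\lambda(w_i),\qquad t_{i+1}=t_i+\lambda_i/2.$$
Since $\lambda\geq W$, there is a last index $m$ with $t_m\leq L$. We have $\lambda_i/2\leq\lambda\circ c\leq3\lambda_i/2$ on $[t_i,t_{i+1}]\cap[0,L]$.

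If $m=0$, then $L<\lambda_0/2$ and
$$\phi(y)-\psi(z)\leq L^p\leq L(\lambda_0/2)^{p-1}\leq\int_c\lambda^{p-1}.$$

If $m\geq1$, then $\int_c\lambda^{p-1}\geq\sum_{i<m}(\lambda_i/2)^p$ and $\lambda_m\leq3\lambda_{m-1}/2$. So $\sum_{i\leq m}\lambda_i^p\lesssim\int_c\lambda^{p-1}$. Choose $(y_i,z_i)\in\supp\gamma$ attaining the minimum in $\lambda(w_i)$. Both points are within $\lambda_i$ of $w_i$, and $\phi(y_i)\geq\psi(z_i)$. Hence
\begin{align*}
\phi(y)-\psi(z)&\leq[\phi(y)-\psi(z_0)]+\sum_{i<m}[\phi(y_i)-\psi(z_{i+1})]+[\phi(y_m)-\psi(z)]\\
&\leq\lambda_0^p+\sum_{i<m}(3\lambda_i)^p+(3\lambda_m/2)^p\ \lesssim\int_c\lambda^{p-1},
\end{align*}
which proves (\ref{eq:claim}).

Now set $v(w):=\min_{z\in\supp\nu}[\psi(z)+C_0\Theta(w,z)]$. Then $v\leq\psi$ on $\supp\nu$, and $v\geq\phi$ on $\supp\mu$ by (\ref{eq:claim}). Consequently
\begin{equation}\label{eq:v}
\int v\,d(\mu-\nu)\geq W^p,\qquad|v(w)-v(w')|\leq C_0|w-w'|\big(\lambda(w)+|w-w'|\big)^{p-1}.
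\end{equation}

\mb {\bf Step 2~: regularization at the scale $\lambda$.} Let $K=24\sqrt d$ and $\varepsilon\in(0,1)$. Fix a smooth probability density supported in the unit ball, and let $\kappa_j$ be its dilate supported in $B(0,\varepsilon2^j)$. We set
$$v_j:=\kappa_j*v,\qquad\eta_j:=\kappa_j*\ind_{\{\lambda\leq K2^j\}},\qquad\chi_j:=\eta_j-\eta_{j-1}.$$
We have $\eta_j=1$ where $\lambda\leq(K-1)2^j$, and $\eta_j=0$ where $\lambda\geq(K+1)2^j$. So $(\chi_j)$ is a nonnegative, locally finite partition of unity. Both $\chi_j$ and $\nabla\eta_j$ are supported in
$$\Omega_j:=\{K2^{j-2}\leq\lambda\leq K2^{j+1}\}.$$
Let $u:=\sum_j\chi_jv_j$. A summation by parts gives $\nabla u=\sum_jg_j$ with
$$g_j:=\chi_j\nabla v_j+(v_j-v_{j+1})\nabla\eta_j.$$

By (\ref{eq:v}), $v$ is $C2^{j(p-1)}$-Lipschitz on $B(w,2^{j+1})$ for every $w\in\Omega_j$. It follows that $|u-v|\lesssim\varepsilon\lambda^p$, with a constant independent of $\varepsilon$. By (\ref{eq:lambda}) and (\ref{eq:v}), we can fix $\varepsilon=\varepsilon(p,d)$ so that
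$$\int u\,d(\mu-\nu)\geq W^p/2.$$
With this $\varepsilon$, we have on $\Omega_j$, for $1\leq|\alpha|\leq d+1$,
$$|v_j-v_{j+1}|\lesssim2^{jp},\qquad|\partial^\alpha v_j|+|\partial^\alpha v_{j+1}|\lesssim2^{j(p-|\alpha|)},\qquad|\partial^\alpha\eta_j|+|\partial^\alpha\chi_j|\lesssim2^{-j|\alpha|}.$$
So (\ref{eq:test}) holds after we divide $u$ and the $g_j$ by a constant depending on $p$ and $d$.

Finally, $\lambda\geq6\sqrt d\,2^j$ on $\supp g_j$. If $g_j\not\equiv0$ on $B(y,3\sqrt d\,2^j)$, then $\lambda(y)\geq3\sqrt d\,2^j\geq2^j$. Thus $\M u\leq\lambda$, and (\ref{eq:lambda}) ends the proof. \findem

\begin{cor}
There is $\varepsilon_0=\varepsilon_0(p,d)>0$ such that (\ref{eq:max}) holds for all finitely supported probability measures, the supremum being taken over the test functions.
\end{cor}

\dem Theorem \ref{thm:reverse} gives $(a)$ for small $\varepsilon_0$. Proposition \ref{prop:easy} and Young's inequality give $(b)$. \findem

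\section{Interpolation of Poincar\'e inequalities.}\label{sec:interp}

\subsection{Reconstruction operators.}

Let $X$ be a finite set, $S$ a finite probability space, and $(x,s)\mapsto xs$ a map from $X\times S$ to $X$. We think of $(x,s)$ as an edge from $x$ to $xs$. For $F:X\to\R$ we write
$$\delta F(x,s):=F(xs)-F(x).$$

\begin{df}
A \emph{reconstruction operator} is a linear map $R$, from functions on $X$ to functions on $X\times S$, such that for all $f,F:X\to\R$,
\begin{equation}\label{eq:rec}
\E_x\big[f\,(F-\E F)\big]=\E_{x,s}\big[Rf\ \delta F\big].
\end{equation}
It is \emph{of type} $(A_\infty,A,B)$, with $B\geq1$, if for every $f$,
\begin{align}
\|Rf\|_{L^\infty(X\times S)}&\leq A_\infty\|f\|_\infty,\label{eq:R1}\\
\max_x\|Rf(x,\cdot)\|_{L^{p'}(S)}&\leq A\|f\|_\infty,\label{eq:R2}\\
\|Rf\|_{L^r(X\times S)}&\leq B\|f\|_{L^r(X)}\qquad\text{for all }r\in I_p.\label{eq:R3}
\end{align}
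\end{df}

By duality, (\ref{eq:rec}) and (\ref{eq:R3}) imply the scalar Poincar\'e inequality
\begin{equation}\label{eq:scalar}
\|F-\E F\|_q\leq B\|\delta F\|_q\qquad\text{for }p\leq q\leq p+1.
\end{equation}
Our main inequality is its version for measures.

\begin{thm}\label{thm:main}
Assume that there is a reconstruction operator of type $(A_\infty,A,B)$. Then every family $(\mu_x)_{x\in X}$ in $\PP_p(\R^d)$ satisfies
$$\E_{x,x'}W_p^p(\mu_x,\mu_{x'})\lesssim\Big[A_\infty+(A+B)B^{p-1}\log(eB)\Big]\ \E_{x,s}W_p^p(\mu_x,\mu_{xs}).$$
\end{thm}

The rest of this section is devoted to its proof. By density, we may assume that all the $\mu_x$ are finitely supported. Let $\gamma_{x,s}$ be an optimal coupling of $\mu_x$ and $\mu_{xs}$, and
$$\bar\mu:=\E_x\mu_x,\qquad\WW:=\E_xW_p^p(\mu_x,\bar\mu),\qquad\EE:=\E_{x,s}\int|y-z|^p\,d\gamma_{x,s}.$$
The left side of the theorem is at most $2^p\WW$, so we have to bound $\WW$. We fix
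$$\tau:=\log(eB),\qquad q:=p+1/\tau\in(p,p+1].$$
Then $B^q\leq eB^p$, and summing two geometric series gives
\begin{equation}\label{eq:geom}
\sum_{j\in\Z}2^{jp}\min\big(1,t2^{-j}\big)^q\lesssim\tau\,t^p\qquad\text{for }t\geq0.
\end{equation}

\subsection{Comparison with the mean measure.}

The measures $\mu_x$ may be mutually singular. We show that above a certain stopping scale they are dominated by $\bar\mu$, and that this scale is small. The use of $q$-th roots of masses recalls Matou\v sek's extrapolation argument \cite{Ma}.

\begin{df}
A cube $Q\in\D$ is \emph{heavy} for $x$ if $\mu_x(Q)>2^{p+1}\bar\mu(3Q)$. We set
$$r_x(y):=\sup\{\ell(Q),\ Q\ni y\text{ is heavy for }x\}.$$
\end{df}

\begin{prop}\label{prop:heavy}
We have $\displaystyle\E_x\int r_x^p\,d\mu_x\lesssim\tau B^p\,\EE$.
\end{prop}

\dem For $Q\in\D_j$, let
$$\zeta_Q:=\big(1-2^{-j}\dist(\cdot,Q)\big)_+,\qquad F_Q(x):=\|\zeta_Q\|_{L^q(\mu_x)}.$$
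Since $\ind_Q\leq\zeta_Q\leq\ind_{3Q}$, we have $F_Q(x)^q\geq\mu_x(Q)$ and, by Jensen's inequality, $(\E F_Q)^q\leq\bar\mu(3Q)$. If $Q$ is heavy for $x$, then $F_Q(x)>2\,\E F_Q$, and so
$$\mu_x(Q)\leq2^q|F_Q(x)-\E F_Q|^q.$$
By (\ref{eq:scalar}) and the triangle inequality in $L^q(\gamma_{x,s})$,
$$\E_x\big[\mu_x(Q)\ind_{\{Q\text{ heavy for }x\}}\big]\lesssim B^q\,\E_{x,s}\int|\zeta_Q(y)-\zeta_Q(z)|^q\,d\gamma_{x,s}.$$
The bounded overlap of the cubes $3Q$ gives
$$\sum_{Q\in\D_j}|\zeta_Q(y)-\zeta_Q(z)|^q\lesssim\min\big(1,|y-z|2^{-j}\big)^q.$$
Now $r_x(y)^p$ is at most the sum of $\ell(Q)^p$ over the heavy cubes containing $y$. We conclude by summing over $j$ with (\ref{eq:geom}). \findem

\subsection{Proof of Theorem \ref{thm:main}.}

\noindent{\bf Step 1~: duality.} For each $x$, let $u_x$ be the test function given by Theorem \ref{thm:reverse} for the pair $(\mu_x,\bar\mu)$, with $\nabla u_x=\sum_jg_{j,x}$. Let $X_Q$ be the set of $x$ such that $Q$ is active for $u_x$. By (\ref{eq:active}),
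\begin{equation}\label{eq:XQ}
\sum_{Q\in\D}\ell(Q)^p\,\bar\mu(3Q)\,\frac{|X_Q|}{|X|}\lesssim\E_x\|\M u_x\|_{L^p(\bar\mu)}^p\lesssim\WW.
\end{equation}
We let $R$ act on the variable $x$, for each fixed $w\in\R^d$ and each coordinate~:
$$U_{x,s}(w):=R[u_\cdot(w)](x,s),\qquad G_{j,x,s}(w):=R[g_{j,\cdot}(w)](x,s).$$
Then $\nabla U_{x,s}=\sum_jG_{j,x,s}$. Apply (\ref{eq:rec}) to $f(x)=u_x(w)$ and $F(x)=\mu_x(\{w\})$, and sum over $w\in\supp\bar\mu$. We obtain
\begin{align}
\WW\lesssim\E_x\int u_x\,d(\mu_x-\bar\mu)&=\E_{x,s}\int\big(U_{x,s}(z)-U_{x,s}(y)\big)\,d\gamma_{x,s}\nonumber\\
&\leq\E_{x,s}\int\sum_j|y-z|\sup_{[y,z]}|G_{j,x,s}|\,d\gamma_{x,s}.\label{eq:sum}
\end{align}

\mb {\bf Step 2~: local bounds.} By (\ref{eq:R1}) and (\ref{eq:test}),
\begin{equation}\label{eq:G}
\|G_{j,x,s}\|_{L^\infty(\R^d)}\lesssim A_\infty2^{j(p-1)}.
\end{equation}
For $Q\in\D_j$, put
$$h_Q(x,s):=2^{-j(p-1)}\sup_{3Q}|G_{j,x,s}|.$$
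The Sobolev embedding $W^{d,1}\subset L^\infty$ on a cube gives
$$h_Q(x,s)\lesssim\sum_{|\alpha|\leq d}\ell(Q)^{-d}\int_{3Q}\Big|R\big[2^{j(|\alpha|+1-p)}\partial^\alpha g_{j,\cdot}(w)\big](x,s)\Big|\,dw.$$
For $w\in3Q$, the function on $X$ to which $R$ is applied is bounded by $\ind_{X_Q}$. So Minkowski's inequality, with (\ref{eq:R2}) and (\ref{eq:R3}), yields
\begin{equation}\label{eq:h}
\max_x\|h_Q(x,\cdot)\|_{L^{p'}(S)}\lesssim A,\qquad\E_{x,s}\,h_Q^{q'}\lesssim B^{q'}\frac{|X_Q|}{|X|}.
\end{equation}

\mb {\bf Step 3~: splitting of the scales.} We write the right side of (\ref{eq:sum}) as $T_1+T_2+T_3$, according to the three cases
$$2^j<|y-z|,\qquad|y-z|\leq2^j\leq r_x(y),\qquad|y-z|\leq2^j\text{ and }r_x(y)<2^j.$$
The first part is estimated by (\ref{eq:G})~:
$$T_1\lesssim A_\infty\EE.$$
In the other two cases, $[y,z]\subset3Q_j(y)$, where $Q_j(y)$ is the cube of $\D_j$ containing $y$. So the term of index $j$ is at most $|y-z|\,2^{j(p-1)}h_{Q_j(y)}(x,s)$.

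For $T_2$, write $d\gamma_{x,s}=d\mu_x(y)\,\gamma_{x,s}(dz|y)$ and set
$$V_x(y)^p:=\E_s\int|y-z|^p\,\gamma_{x,s}(dz|y),\qquad\text{so that}\qquad\E_x\int V_x^p\,d\mu_x=\EE.$$
For fixed $x$, $y$ and $j$, H\"older's inequality in $(s,z)$ and (\ref{eq:h}) give
$$\E_s\int|y-z|\,h_{Q_j(y)}(x,s)\,\gamma_{x,s}(dz|y)\lesssim A\,V_x(y).$$
We sum over $2^j\leq r_x(y)$, then use H\"older's inequality and Proposition \ref{prop:heavy}~:
$$T_2\lesssim A\,\E_x\int V_x\,r_x^{p-1}\,d\mu_x\lesssim A\,\EE^{1/p}(\tau B^p\EE)^{1/p'}\leq\tau AB^{p-1}\EE.$$

In $T_3$, the cube $Q_j(y)$ is not heavy for $x$. The term of index $j$ is at most $2^{jp}\cdot|y-z|2^{-j}\cdot h_{Q_j(y)}(x,s)$. H\"older's inequality with exponents $q$ and $q'$ gives $T_3\leq Y_1^{1/q}Y_2^{1/q'}$, where
\begin{align*}
Y_1&:=\E_{x,s}\int\sum_{2^j\geq|y-z|}2^{jp}\big(|y-z|2^{-j}\big)^q\,d\gamma_{x,s},\\
Y_2&:=\sum_{Q\in\D}\ell(Q)^p\,\E_{x,s}\Big[\mu_x(Q)\,\ind_{\{Q\text{ not heavy for }x\}}\,h_Q(x,s)^{q'}\Big].
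\end{align*}
By (\ref{eq:geom}), $Y_1\lesssim\tau\EE$. In $Y_2$ we bound $\mu_x(Q)$ by $2^{p+1}\bar\mu(3Q)$, which does not depend on $x$. Then (\ref{eq:h}) and (\ref{eq:XQ}) give $Y_2\lesssim B^{q'}\WW$.

Altogether,
$$\WW\lesssim\big(A_\infty+\tau AB^{p-1}\big)\EE+B(\tau\EE)^{1/q}\,\WW^{1/q'}.$$
Since $\WW$ is finite, it follows that $\WW\lesssim(A_\infty+\tau AB^{p-1}+\tau B^q)\,\EE$. As $B^q\leq eB^p$, the theorem is proved. \findem

\begin{cor}\label{cor:dist}
Let $\Pi$ be the expression in brackets in Theorem \ref{thm:main}. Let $\rho$ be a metric on $X$ such that $\rho(x,xs)\leq1$ for all $(x,s)$, and $\rho(x,x')\geq D$ for at least half of the pairs $(x,x')$. Then $c_{p,d}(X,\rho)\gtrsim D\,\Pi^{-1/p}$.
\end{cor}

\dem If $t\rho\leq W_p\leq Kt\rho$, then Theorem \ref{thm:main} gives $(tD)^p/2\lesssim\Pi(Kt)^p$. \findem

\section{Applications to metric embeddings.}\label{sec:appl}

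\subsection{Expanders and snowflakes.}

\noindent{\bf Proof of Theorem \ref{thm:B} :} Let $S$ label the neighbours of each vertex, and $\LL F(x):=-\E_s\,\delta F(x,s)$. With $\Phi$ as in Lemma \ref{lem:gap}, the symmetry of the graph gives
$$\E_x[f(F-\E F)]=\E_x[F\,\LL\Phi]=\tfrac12\,\E_{x,s}[\delta\Phi\ \delta F].$$
So $Rf:=\frac12\delta\Phi$ is a reconstruction operator, and $\|Rf\|_r\leq\|\Phi\|_r$ for every $r$. Integrating (\ref{eq:gap1}) and (\ref{eq:gap2}) in $t$, we see that we can take
$$A_\infty=A\simeq\beta^{-1}\log n,\qquad B\simeq\beta^{-1}.$$
Theorem \ref{thm:main} then gives the inequality.

There are $3$-regular graphs of arbitrarily large size $n$ with a spectral gap bounded below by an absolute constant \cite{HLW}. Let $\rho$ be the graph distance. Counting the points of a ball shows that $\rho\gtrsim\log n$ for half of the pairs. Corollary \ref{cor:dist} yields
\begin{equation}\label{eq:exp}
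c_{p,d}(X,\rho^\theta)\gtrsim(\log n)^{\theta-1/p},
\end{equation}
which is unbounded for $\theta>1/p$. For $\theta\leq1/p$ and $d\geq3$, one applies (\ref{eq:ANN}) to the metric $\rho^{\theta p}$. \findem

\begin{cor}
Let $(X,\rho)$ be as in (\ref{eq:exp}).
\begin{itemize}
\item For $d\geq3$ and $1/p\leq\theta\leq1$, we have $c_{p,d}(X,\rho^\theta)\simeq(\log n)^{\theta-1/p}$.
\item For $1<r<p$, the finite subsets of $\PP_r(\R^3)$ do not embed in $\PP_p(\R^d)$ with bounded distortion.
\end{itemize}
\end{cor}

\dem The diameter of $X$ is $O(\log n)$, so the upper bound follows from (\ref{eq:ANN}). For the second point, $(X,\rho^{1/r})$ embeds in $\PP_r(\R^3)$ with distortion $2$ by (\ref{eq:ANN}), and we use (\ref{eq:exp}) with $\theta=1/r$. \findem

\subsection{A family of circulant graphs.}

We combine two known devices. One is a lattice whose dual has no short vector, as in the flat tori of Khot and Naor \cite{KN}. The other is a norm whose unit ball has few vertices, as in Gluskin's work \cite{G}. We also discretize very finely, so that $B$ is large and the term $A_\infty$ in Theorem \ref{thm:main} is harmless.

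Let $k$ be large in terms of $p$. We set
$$L:=\Big\lceil4+\frac1{p-1}\Big\rceil,\qquad M:=k^L,\qquad\beta:=\frac k{13M^2},$$
and we choose a prime $n\in[M^k,2M^k]$. Thus $\log n\simeq k\log k$. Let $X:=\Z/n\Z$.

\begin{lem}\label{lem:gen}
There are $a_1,\dots,a_k\in X$ such that, for every nonzero $\xi\in X$,
$$\sum_{i=1}^k\big(2-2\cos(2\pi\xi a_i/n)\big)\geq\beta.$$
\end{lem}

\dem Choose the $a_i$ independently and uniformly. For $\xi\neq0$, the vector $(\xi a_i)_i$ is uniform in $X^k$. Represent it in $(-n/2,n/2)^k$. By Lemma \ref{lem:count}, its Euclidean norm is at most $n\sqrt k/(14M)$ with probability at most $(2M)^{-k}$. Since $n(2M)^{-k}<1$, there is a choice for which this happens for no $\xi\neq0$. We conclude with the inequality $2-2\cos(2\pi t)\geq16t^2$ for $|t|\leq1/2$. \findem

Define $\iota:\Z^k\to X$ by $\iota(m):=\sum m_ia_i$. It is onto, because $n$ is prime and some $a_i$ is nonzero. Let $S$ be the disjoint union of the multiset $\Sigma$ of Lemma \ref{lem:signs} and of the canonical basis $\{e_1,\dots,e_k\}$. Each of these two parts has probability $1/2$, spread uniformly. We put $xs:=x+\iota(s)$. We consider two metrics on $X$~:
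\begin{itemize}
\item the graph distance $\rho$ for the generators $\pm\iota(s)$, $s\in S$~;
\item the flat distance $\rho_0(x,x'):=k^{-1/2}\min\{|m|,\ \iota(m)=x-x'\}$.
\end{itemize}
The space $(X,\rho_0)$ is a subset of the flat torus $\R^k/\ker\iota$, dilated by $k^{-1/2}$. For both metrics, the distance from $x$ to $xs$ is at most $1$.

\begin{lem}\label{lem:far}
For half of the pairs $(x,x')$, we have $\rho_0(x,x')\gtrsim M$. For half of the pairs, we have $\rho(x,x')\gtrsim M\sqrt{k/\log k}$.
\end{lem}

\dem By Lemma \ref{lem:count}, a $\rho_0$-ball of radius $M/14$ has at most $(M/2)^k\leq n/2$ points.

For $\rho$ we use Maurey's empirical method \cite{Pi}. Let $\mathcal K$ be the convex hull of $\pm S$, and
$$N_0:=\lfloor k/\log(2|S|)\rfloor\gtrsim k/\log k.$$
A point of $\mathcal K$ is the mean of a random element of $\pm S$. Averaging $N_0$ independent copies, we see that it lies within $\sqrt{k/N_0}$ of an average of $N_0$ elements of $\pm S$. There are at most $(2|S|)^{N_0}\leq e^k$ such averages.

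Let $D:=M\sqrt{N_0}/(14e)$. Then $D\mathcal K$ is covered by $e^k$ balls of radius $M\sqrt k/(14e)$. By Lemma \ref{lem:count}, it contains at most $(M/2)^k\leq n/2$ points of $\Z^k$. The $\rho$-ball of radius $D$ about $0$ is contained in the image of these points by $\iota$. \findem

\subsection{The reconstruction operator of these graphs.}

Let
$$\partial_iF(x):=F(x+a_i)-F(x),\qquad|\partial F|^2:=\sum_i|\partial_iF|^2,\qquad\LL:=\sum_i\partial_i^*\partial_i.$$
The eigenvalues of $\LL$ on the nontrivial characters are the sums in Lemma \ref{lem:gen}, so Lemma \ref{lem:gap} applies. Given $f$, let $\Phi$ be as in that lemma. We estimate its derivatives by moving the derivative onto the transition probabilities, as is done on the discrete cube in \cite{IHV}.

\begin{lem}\label{lem:Phi}
We have
\begin{align}
\big\||\partial\Phi|\big\|_r&\lesssim Mk^{-1/2}\|f\|_r&&\text{for }r\in I_p,\label{eq:P1}\\
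\big\||\partial\Phi|\big\|_\infty&\lesssim M\sqrt{\log k}\,\|f\|_\infty,\label{eq:P2}\\
\|\partial_i\partial_l\Phi\|_r&\lesssim\log k\,\|f\|_r&&\text{for }r\in I_p\cup\{\infty\}.\label{eq:P3}
\end{align}
\end{lem}

\dem Let $N$ and $N'$ be independent vectors, each made of $k$ independent Poisson variables of mean $t$. Then $H_tf(x)=\E f(x+\iota(N-N'))$. The identity $\E\varphi(N_i+1)=\E[\varphi(N_i)N_i/t]$ gives
$$\partial_iH_tf(x)=\E\big[f(x+\iota(N-N'))\,Z_i\big],\qquad Z_i:=N_i/t-1.$$
The $Z_i$ are independent and centered, and $\|Z_i\|_{p+1}\lesssim t^{-1/2}$ for $t\geq1$. By the Marcinkiewicz--Zygmund and Minkowski inequalities, $\|\sum c_iZ_i\|_{p+1}\lesssim t^{-1/2}|c|$. With $r_0=(p+1)'$, H\"older's inequality gives the pointwise bound
$$|\partial H_tf|\lesssim t^{-1/2}\big(H_t|f|^{r_0}\big)^{1/r_0}.$$
Hence
\begin{equation}\label{eq:grad}
\big\||\partial H_tf|\big\|_r\lesssim t^{-1/2}\|f\|_r\qquad\text{for }t\geq1\text{ and }r_0\leq r\leq\infty.
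\end{equation}

For $t\leq2$ we use the trivial bound $2k\|f\|_r$ instead. For $t\geq2$ we write $\partial H_tf=\partial H_{t/2}(H_{t/2}-\E)f$. Thus
$$\big\||\partial\Phi|\big\|_r\lesssim\Big(k+\int_2^\infty t^{-1/2}\|H_{t/2}-\E\|_{r\to r}\,dt\Big)\|f\|_r.$$
For $r\in I_p$, (\ref{eq:gap2}) bounds the integral by $C\beta^{-1/2}\simeq Mk^{-1/2}$. For $r=\infty$, (\ref{eq:gap1}) bounds it by $C\sqrt T$, where
$$T:=\beta^{-1}\log n\simeq M^2\log k.$$
Since $M\geq k^4$, this proves (\ref{eq:P1}) and (\ref{eq:P2}).

All the operators involved commute. For $t\geq3$ we split $H_t$ into three equal factors and apply (\ref{eq:grad}) to two of them. With (\ref{eq:gap1}), this gives
$$\|\partial_i\partial_l\Phi\|_r\lesssim\Big(1+\int_3^\infty t^{-1}\min\big(2,\sqrt n\,e^{-\beta t/3}\big)\,dt\Big)\|f\|_r\lesssim\log T\,\|f\|_r,$$
which is (\ref{eq:P3}). \findem

\begin{prop}\label{prop:circ}
There is a reconstruction operator of type $(A_\infty,A,B)$ with
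$$A_\infty\simeq M\sqrt{k\log k},\qquad A\simeq M\sqrt{\log k},\qquad B\simeq M/\sqrt k.$$
\end{prop}

\dem Since $\LL\Phi=f-\E f$, we have
\begin{equation}\label{eq:ibp}
\E_x[f(F-\E F)]=\sum_l\E_x[\partial_l\Phi\ \partial_lF].
\end{equation}
For $s\in\Sigma$, we go from $0$ to $s$ by changing one coordinate at a time. This gives vectors $m_{s,l}\in\{-1,0,1\}^k$ such that
$$\delta F(x,s)=\sum_ls_l\,\partial_lF\big(x+\iota(m_{s,l})\big).$$
We define
\begin{align*}
R_0f(x,s)&:=\sum_is_i\,\partial_i\Phi(x)\qquad(s\in\Sigma),\\
b_l(x)&:=\E_{s\in\Sigma}\sum_is_is_l\Big[\partial_i\Phi(x)-\partial_i\Phi\big(x-\iota(m_{s,l})\big)\Big].
\end{align*}
Translating $x$, and using the orthogonality of the $s_i$, we find
$$\E_x\E_{s\in\Sigma}\big[R_0f\ \delta F\big]=\sum_l\E_x\big[(\partial_l\Phi-b_l)\,\partial_lF\big].$$
By (\ref{eq:ibp}), the identity (\ref{eq:rec}) therefore holds with
$$Rf(x,s):=2R_0f(x,s)\quad(s\in\Sigma),\qquad Rf(x,e_l):=2k\,b_l(x).$$

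Each bracket in $b_l$ is a sum of at most $k$ translated second differences of $\Phi$, with signs. By (\ref{eq:P3}), for $r\in I_p\cup\{\infty\}$,
$$\|2k\,b_l\|_r\lesssim k^3\log k\,\|f\|_r\lesssim Mk^{-1/2}\|f\|_r.$$
So the edges $e_l$ are acceptable in (\ref{eq:R1}), (\ref{eq:R2}) and (\ref{eq:R3}). For the other edges, the Cauchy--Schwarz inequality and Lemma \ref{lem:signs} give
$$|R_0f(x,s)|\leq\sqrt k\,|\partial\Phi|(x),\qquad\|R_0f(x,\cdot)\|_{L^r(\Sigma)}\lesssim|\partial\Phi|(x)\quad(r\leq p').$$
We conclude with (\ref{eq:P1}) and (\ref{eq:P2}). \findem

\noindent{\bf Proof of Theorems \ref{thm:A} and \ref{thm:C} :} By the choice of $L$, we have $B^{p-1}\gtrsim k$, and so $A_\infty\lesssim AB^{p-1}$. Also $B\lesssim A$ and $\log(eB)\simeq\log k$. The constant of Corollary \ref{cor:dist} thus satisfies
$$\Pi\lesssim M^p\,k^{-\frac{p-1}2}(\log k)^{3/2}.$$
With Lemma \ref{lem:far}, we obtain
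$$c_{p,d}(X,\rho_0)\gtrsim k^{\frac{p-1}{2p}}(\log k)^{-\frac3{2p}},\qquad c_{p,d}(X,\rho)\gtrsim k^{1-\frac1{2p}}(\log k)^{-\frac12-\frac3{2p}}.$$
The first inequality is Theorem \ref{thm:C}. Since $k\simeq\log n/\log\log n$, the second one gives
$$c_{p,d}(X,\rho)\gtrsim(\log n)^{1-\frac1{2p}}(\log\log n)^{-\frac32-\frac1p}.$$
This proves Theorem \ref{thm:A} for the primes $n$ that we have used. Consecutive values of $k$ give comparable values of $\log n$, so the other sizes are obtained by adding points to $X$. \findem

\begin{rem}
The dimension $d$ entered through the bounded overlap of the cubes and through the Sobolev embedding. The constant in Theorem \ref{thm:main} must depend on it. Indeed $n\Z^k\subset\ker\iota$, so a point of $X$ is a finite coset in $(\R/n\Z)^k$. Realize this torus as a product of round circles in $\R^{2k}$, and send each coset to its uniform measure. The Wasserstein distance between two such measures is the Euclidean distance between the cosets. Hence $c_{p,2k}(X,\rho_0)\leq\pi/2$.
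\end{rem}

\mb Let us compare these results with \cite{ANN} and \cite{Z}. For $p\leq2$, the bound (\ref{eq:exp}) has the same order as the one given there by Markov type. For $p>2$, it replaces the exponent $\theta-1/2$ by the optimal one, $\theta-1/p$. Theorem \ref{thm:A} improves the exponent $1/2$ for every $p>1$. Our arguments say nothing about $p=1$.

Problem A was motivated by the metric cotype dichotomy problem of Mendel and Naor \cite{MN1}. It asks for a universal $\alpha>0$ such that every metric space which does not contain all finite metrics with bounded distortion forces distortion $(\log n)^\alpha$ on some $n$-point spaces. We do not settle that problem. Theorem \ref{thm:A} shows that the spaces $\PP_p(\R^d)$, $p>1$, satisfy its conclusion with an exponent larger than $1/2$.

\gb One question remains open. Bourgain's theorem \cite{Bo} gives $c_{p,d}(X,\rho)\lesssim\log n$ for every $n$-point space, because finite subsets of $L^p$ embed almost isometrically in $\PP_p(\R)$. For $d\geq3$, the exponent of the worst distortion therefore lies between $1-\frac1{2p}$ and $1$, and we do not know its value.

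\end{document}
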